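\documentclass{amsart}
\usepackage{amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathcal E}
\newcommand{\f}{\bm f}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\capto}{\stackrel{\cp}{\longrightarrow}}
\newcommand{\ex}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stahl's theorem at a natural boundary]{Kolchin, Pad\'e, Poincar\'e, and P\'olya:\\ Stahl's theorem at a natural boundary}
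\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The convergence theory of Nuttall and Stahl for diagonal Pad\'e approximants requires a singular set of capacity zero, and fails in general without this hypothesis. We prove that its conclusions hold for the classical functions with a natural boundary: modular forms of any weight, mock theta functions, and automorphic functions of Fuchsian and quasi-Fuchsian groups. The approximants converge in capacity in the whole domain of existence, at the rate given by its Green function, and their poles are distributed on the natural boundary according to harmonic measure. We prove the same for Hermite--Pad\'e polynomials of type I. The key is an analogue of Roth's theorem, which answers Kolchin's question for the non-linear differential equations of modular forms. By a second method we show that the Pad\'e approximants of every power series with integer coefficients that is meromorphic in the unit disc converge to it there in measure.
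\end{abstract}

\maketitle

\section{Pad\'e approximants to functions with a natural boundary}

In 1970 Nuttall \cite{Nu} proved that the diagonal Pad\'e approximants of a function meromorphic in the plane converge in measure. Pommerenke \cite{Pom} replaced measure by capacity and allowed any singular set of capacity zero. When the function is multivalued, the approximants have to select a domain of convergence. Nuttall conjectured, and Stahl \cite{St} proved, that they select the complement of the cut of minimal capacity. The rate of convergence is then given by the Green function, and the poles follow the equilibrium measure of the cut. For functions with finitely many branch points this picture has been refined to strong asymptotics, in particular by Mart\'{\i}nez-Finkelshtein, Rakhmanov and Suetin \cite{MRS} and by Aptekarev and Yattselev \cite{AY}.

In all these results the singularities form a polar set. Examples of Lubinsky \cite{Lu80} and Rakhmanov \cite{Ra} show that convergence in capacity can fail otherwise. Yet some of the most familiar series in analysis, such as
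\begin{equation}\label{classical}
\sum_{n\in\Z}q^{n^2},\qquad \prod_{n\ge1}\frac1{1-q^n},\qquad q\prod_{n\ge1}(1-q^n)^{24},\qquad \sum_{n\ge1}\frac{q^n}{1-q^n},
\end{equation}
are singular on a whole circle. Pad\'e approximants are used to locate natural boundaries numerically, see e.g.\ \cite{YI}, but little has been proved. The known results rest on positivity, as in Markov's theorem, on explicit formulas for the approximants \cite{DL,Lu03,LS}, on the existence of very fast rational approximation \cite{GN}, or on randomness of the coefficients \cite{DV}. For an arbitrary function, Lubinsky \cite{Lu95} obtained an estimate in capacity for a subsequence, near the point of interpolation. We are not aware of a theorem giving convergence in the disc for the series \eqref{classical}.

Part of the difficulty is Diophantine. The rate in Stahl's theorem is only possible if rational functions of degree $n$ cannot match much more than $2n$ coefficients of the series. This is the functional analogue of Roth's theorem. Kolchin \cite{Ko} proved a bound $Cn$ for the solutions of algebraic differential equations, and asked for an improvement of Roth's type. For linear equations the bound $(2+\varepsilon)n$ is due to D.\,V.~and G.\,V.~Chudnovsky \cite{CC} and to Osgood \cite{Os}; see \cite{AY2} for the connection with Pad\'e approximants. Their Wronskian method does not extend to non-linear equations, such as the third order equations satisfied by modular forms. For these, Nesterenko's multiplicity estimate \cite{Ne} has the right order of magnitude, but not the right constant.

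In this paper we approach natural boundaries by two methods. The first uses the self-similarity of the function at the boundary. A symmetry carries a rational approximant to another approximant, whose degree and accuracy near a boundary point are multiplied by the local stretching factor. If the approximant is too good and the factor is close to $1$, the two must nearly coincide, although they have different accuracy. This contradiction gives Roth's exponent and then all the conclusions of Stahl's theorem, for a class that contains \eqref{classical}. No growth condition is needed, and the boundary may be fractal. The second method uses arithmetic. P\'olya \cite{Po} proved that a series with integer coefficients which continues to the complement of a set of capacity less than $1$ is rational. We show that when the capacity equals $1$ its Pad\'e approximants converge.

We borrow several ideas. The passage to subharmonic limits, combined with Grishin's lemma \cite{Gr,So}, comes from the work of Eremenko and Sodin \cite{ES} on value distribution. The comparison of two good approximants is the gap principle of Diophantine approximation, and its extension to several functions uses a maximal rank argument in the spirit of Shidlovskii's lemma \cite{Sh}. The second method refines P\'olya's estimate of Hankel determinants.

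\section{Statement of the problem}\label{sec:statement}

Let $K\subset\C$ be a compact set whose complement $\Omega=\overline\C\setminus K$ is connected and regular for the Dirichlet problem. We denote by $g$ the Green function of $\Omega$ with pole at infinity, extended by zero to $K$, and by $\omega$ the equilibrium measure of $K$, that is, the harmonic measure at infinity. The space of polynomials of degree at most $n$ is $\PP_n$, and $\capto$ means convergence in capacity on compact subsets of $\Omega\cap\C$.

Let $s\ge1$, and let $\f=(f_0,\dots,f_s)^T$ be meromorphic in $\Omega$ and holomorphic at infinity. A vector of \emph{type I Hermite--Pad\'e polynomials} is any non-zero row $\bm Q_n=(Q_{n,0},\dots,Q_{n,s})\in\PP_n^{s+1}$ such that
\begin{equation}\label{HP}
R_n(z):=\bm Q_n(z)\f(z)=\mathcal O\big(z^{-sn-s}\big),\qquad z\to\infty .
\end{equation}
For $\f=(1,f)^T$ we write $\bm Q_n=(-P_n,Q_n)$ and take $P_n$, $Q_n$ relatively prime. Then $\pi_n=P_n/Q_n$ is the \emph{diagonal Pad\'e approximant} to $f$. For a multivalued $f$ with a polar singular set, and with $K$ the cut of minimal capacity, Stahl's theorem asserts that
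\begin{equation}\label{stahl}
|f-\pi_n|^{1/n}\capto e^{-2g},\qquad \frac1n\sum_{Q_n(x)=0}\delta_x\to\omega\quad\text{weakly}.
\end{equation}
We want \eqref{stahl} when $\partial\Omega$ is the natural boundary of $f$.

We write $\D$, $\T$ and $\HH$ for the unit disc, the unit circle and the upper half-plane. A \emph{lattice} is a discrete group of conformal automorphisms of $\D$ or $\HH$ whose quotient has finite hyperbolic area.

\begin{definition}\label{def:types}
(a) Let $\Omega=\{|z|>1\}$, and regard $\f$ as a function of $\tau\in\HH$ through $q=1/z=e^{2\pi i\tau}$. We say that $\f$ is of \emph{modular type} if there is a lattice $\Gamma$ with the following property. For each $\gamma\in\Gamma$ and each open interval $I\subset\R$ not containing the pole of $\gamma$,
\begin{equation}\label{law}
\f\circ\gamma=M\f,\qquad \det M\not\equiv0,
\end{equation}
where the matrix $M=M_{\gamma,I}$ is meromorphic in $\C_I:=(\C\setminus\R)\cup I$.

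(b) Let $\Omega=\phi(\D)$, where $\phi$ is a homeomorphism of $\overline\C$, conformal in $\D$, that conjugates a lattice to a group $\Gamma$ of M\"obius transformations. This covers all finitely generated Fuchsian and quasi-Fuchsian groups of the first kind. We say that $\f$ is of \emph{automorphic type} if \eqref{law} holds for each $\gamma\in\Gamma$ with a rational matrix $M=M_\gamma$.

An index $i$ is \emph{stable} if in all these matrices the $i$-th column vanishes off the diagonal. We say that $\f$ is \emph{independent at the boundary} if there is no point $\xi\in\partial\Omega$ near which $a_0f_0+\dots+a_sf_s=0$ in $\Omega$, with $a_j$ holomorphic at $\xi$ and not all identically zero.
\end{definition}

Condition (a) is a holomorphic variant of Zagier's quantum modularity \cite{Za2}.

\begin{theorem}\label{thm:main}
Let $\f$ be of modular or automorphic type, and independent at the boundary.

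(i) For every compact $L\subset\Omega$ and $\varepsilon>0$ there is a constant $C$ such that, for all $n$ and all non-zero $X\in\PP_n^{s+1}$, the function $X\f$ has at most
$$(s+1+\varepsilon)\,n+C$$
zeros in $L$. Zeros are counted with multiplicity, which at infinity is that of $z^{-n}X\f$.

(ii) If the polynomials in \eqref{HP} are normalized by $\max_K\|\bm Q_n\|=1$, then
$$
\frac1n\log\|\bm Q_n\|\capto g,\qquad \frac1n\log|R_n|\capto -s\,g .
$$

(iii) If $i$ is stable, then also $\frac1n\log|Q_{n,i}|\capto g$, and the zero counting measures of $Q_{n,i}$, divided by $n$, converge weakly to $\omega$.
\end{theorem}

We say that a single function $f$ is of modular or automorphic type if $(1,f)^T$ is, with laws of the form $f\circ\gamma=af+b$. The index of $f$ is then stable, and independence means that $\partial\Omega$ is the natural boundary of $f$.

\begin{corollary}\label{cor:pade}
Let $f$ be of modular or automorphic type, with natural boundary $\partial\Omega$.

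(i) Both assertions \eqref{stahl} hold.

(ii) For every $\varepsilon>0$ there is a $C$ such that, for all rational functions $r$, the difference $f-r$ vanishes at infinity to order at most $(2+\varepsilon)\deg r+C$.

(iii) Let $L\subset\Omega\cap\C$ be a closed Jordan domain free of poles of $f$, and let $\Delta_n$ be the error of best uniform approximation of $f$ on $L$ by rational functions of degree at most $n$. Then $\Delta_n^{1/n}\to\exp(-2/\cp(L,K))$, where $\cp(L,K)$ is the condenser capacity.
\end{corollary}

Assertion (iii) is the conclusion of the theorem of Gonchar and Rakhmanov \cite{GR}, again without a polar singular set. In Section~\ref{sec:lattice} we check that the corollary applies to every non-constant modular form, to Ramanujan's mock theta functions and to all of \eqref{classical}.

Our second theorem needs no symmetry. For $f=\sum_{k\ge0}c_kz^{-k}$ put $H_m=\det(c_{i+j-1})_{i,j=1}^m$. An index $m$ is \emph{normal} if $H_m\ne0$. If $f$ is not rational there are infinitely many normal indices, and we denote by $m^+$ the one following $m$.

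\begin{theorem}\label{thm:integer}
Let $\cp K=1$, and let $f$ be meromorphic in $\Omega$, not rational, with all $c_k\in\Z$.

(i) The full sequence $\pi_n$ converges to $f$ in measure. More precisely, for every compact $L\subset\Omega\cap\C$ and $\varepsilon>0$,
$$
\operatorname{area}\big\{z\in L:\ |f-\pi_n|^{1/n}(z)>e^{-g(z)+\varepsilon}\big\}\to0 .
$$

(ii) A subsequence of $\pi_n$ converges to $f$ in capacity.

(iii) We have $|f-\pi_n|^{1/n}\capto e^{-2g}$ if and only if $m^+/m\to1$ along the normal indices.
\end{theorem}

For $K=\overline\D$ this applies to every integer series in $q=1/z$ that converges for $|q|<1$, for instance to the generating series of the primes or of the M\"obius function.

\section{Green and Jensen, or the flux through a Jordan curve}\label{sec:flux}

We use the standard potential theory of \cite{Ran,ST}. The Riesz measure of $u$ is $\Delta u/2\pi$. In a given domain, $G^\nu$ is the Green potential of the part of $\nu$ lying in that domain, and $\widehat\nu$ is the balayage of that part onto the boundary.

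Given real numbers $n_k\to\infty$ and scalar or vector functions $F_k$, we write
$$
\ex F:=\lim_{k\to\infty}\frac1{n_k}\log\|F_k\|
$$
for the limit locally in measure, the value $-\infty$ being allowed. Suppose that the $F_k$ are holomorphic in a domain and locally $\|F_k\|\le e^{Cn_k}$. Then along a subsequence either the limit is $-\infty$ locally uniformly, or it exists in $L^1_{\rm loc}$ and is subharmonic, and the Riesz measures converge weakly. In both cases Hartogs' lemma holds: $\limsup_k\max_Ln_k^{-1}\log\|F_k\|\le\max_L\ex F$ for compact $L$; see \cite[Theorems 3.2.12 and 3.2.13]{Ho}. We pass to such subsequences without further mention.

Multiplication by a fixed meromorphic matrix with non-zero determinant does not change $\ex F$; in particular, fixed poles are harmless. If $\ex F$ is harmonic, the convergence also holds in capacity on compact sets. This follows from the Riesz decomposition, because the set where $\int\log|z-t|\,d\nu(t)<-\varepsilon$ has capacity at most $\exp(-\varepsilon/\nu(\C))$.

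Let $D$ be a Jordan domain, $\phi:\D\to D$ a conformal map, extended to the boundary, and $\omega_D$ the harmonic measure at $\phi(0)$. We say that a function $w$ has \emph{slope} $\kappa\le+\infty$ at the point $\phi(\zeta)$, $\zeta\in\T$, if
\begin{equation}\label{slope}
\delta^{-1}w\big(\phi(\zeta e^{i\delta\tau})\big)\to\kappa\,\Im\tau,\qquad\delta\to0+,
\end{equation}
locally in measure in $\HH$. Slopes respect inequalities, sums and minima. The measure $\kappa\,\omega_D$ is the \emph{flux} of $w$.

The flux is local and conformally invariant. Indeed, a conformal map between one-sided neighbourhoods of two boundary arcs, read in the disc, is analytic across $\T$ by reflection, and it multiplies both the slope and the arc length by the modulus of its derivative.

\begin{lemma}\label{lem:slope}
Let $p\ge0$ be superharmonic in $D$, with Riesz representation
$$
p(\phi(z))=\int_\D G_\D(z,t)\,d\nu(t)+\int_\T\frac{1-|z|^2}{|\eta-z|^2}\,d\sigma(\eta).
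$$
Then $p$ has at every point $\phi(\zeta)$ the slope
\begin{equation}\label{formula}
\int_\D\frac{1-|t|^2}{|\zeta-t|^2}\,d\nu(t)+\int_\T\frac{2\,d\sigma(\eta)}{|\zeta-\eta|^2}.
\end{equation}
In particular:
\begin{enumerate}
\item[(a)] the slope is positive unless $p\equiv0$;
\item[(b)] the flux of the Green potential of a finite measure is the balayage of that measure;
\item[(c)] if the total flux is finite, $p$ is the Green potential of a finite measure;
\item[(d)] the Poisson integral of $b\ge0$ has infinite slope a.e.\ on $\{b>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G_\D(z,t)=\frac12\log\big(1+(1-|z|^2)(1-|t|^2)|z-t|^{-2}\big)$. Put $z=\zeta e^{i\delta\tau}$ and divide by $\delta$. Each of the two kernels then tends, locally uniformly in $\tau$, to $\Im\tau$ times the corresponding kernel in \eqref{formula}. If \eqref{formula} is infinite, Fatou's lemma finishes the proof.

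Otherwise we use dominated convergence in $L^1(L)$, with $L\subset\HH$ compact. The norm in $L^1(L)$ of each rescaled kernel is at most $C_L$ times the kernel in \eqref{formula}. For $\eta$, and for $t$ at distance at least $c_L\delta$ from the points $z$, this holds because $|\zeta-\eta|\le C|z-\eta|$ and $|\zeta-t|\le C|z-t|$. For the remaining $t$ we have $1-|t|\asymp|\zeta-t|\asymp\delta$ if $c_L$ is small, and the logarithm is integrable.

Now (a) is clear, (b) and (c) follow by integrating \eqref{formula} over $\T$, and (d) holds at the Lebesgue points of $b$.
\end{proof}

From here to the end of Section~\ref{sec:lattice}, $J=\partial\Omega$ is a Jordan curve. Let $\Omega^+=\Omega$, let $\Omega^-$ be the interior of $J$, and let $\omega^-$ be a harmonic measure of $\Omega^-$. We fix a homeomorphism $\phi$ of $\overline\C$ that maps $\D$ conformally onto $\Omega$, with $\phi(0)=\infty$. On $J$, ``a.e.'' refers to $\omega$, and $d\mu/d\omega$ is the density of the absolutely continuous part of $\mu$. We put
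$$
\kappa^+(w):=\text{slope of $w$ in }\Omega^+,\qquad \kappa^-(w):=(\text{slope of $w$ in }\Omega^-)\cdot\frac{d\omega^-}{d\omega},
$$
with $\kappa^-(w)=0$ where the last factor vanishes. These are the densities of the two fluxes with respect to $\omega$.

Let $U\not\equiv-\infty$ be subharmonic, with Riesz measure $\mu$, in a domain $V\subset\C$ that meets $J$. Let $v\le U$ be subharmonic or identically $-\infty$ in each component of $V\cap\Omega^\pm$. Then $\kappa^\pm(U-v)$ exists a.e.\ on $V\cap J$. Indeed, each point of $V\cap J$ lies on an open arc $I$ for which there are Jordan domains $D^\pm\subset\Omega^\pm$, with closures in $V$, that coincide with $\Omega^\pm$ near $I$. Let $G_\pm^\mu$ be the Green potentials in $D^\pm$. The function $U-v+G_\pm^\mu$ is non-negative and superharmonic, or identically $+\infty$, and $G_\pm^\mu$ has finite flux. So Lemma~\ref{lem:slope} applies.

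The next lemma bounds the flux of such a difference when $v$ is subharmonic across $J$. The second half of its proof is the argument of Grishin's lemma.

\begin{lemma}\label{lem:key}
Let $U$, $\mu$ and $V$ be as above, let $v\le U$ be subharmonic or identically $-\infty$ in all of $V$, and put $d=U-v$. Then a.e.\ on $V\cap J$,
$$
\text{either}\qquad\kappa^+(d)=\infty\qquad\text{or}\qquad\kappa^+(d)+\kappa^-(d)\le\frac{d\mu}{d\omega}.
$$
\end{lemma}

\begin{proof}
We may assume that $v\not\equiv-\infty$, and work on an arc $I$ as above. By the Poisson--Jensen formula in $D^+$, both $U$ and $v$ are finite a.e.\ on $I$, and $d+G_+^\mu$ majorizes the Poisson integral of $d$. By Lemma~\ref{lem:slope}(d), $\kappa^+(d)=\infty$ a.e.\ where $d>0$. It remains to consider the set $Z=\{x\in I:U(x)=v(x)>-\infty\}$.

Let $g_\pm$ be a Green function of $D^\pm$, and let $A>0$. By Lemma~\ref{lem:slope}(c), $p_\pm=\min(d+G_\pm^\mu,Ag_\pm)$ is the Green potential of a finite measure. A potential $G_\pm^\nu$, extended by zero outside $D^\pm$, equals $\int\log|z-t|\,d(\widehat\nu-\nu)(t)$ quasi-everywhere. Hence
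$$
h=d+(G_+^\mu-p_+)+(G_-^\mu-p_-)\ge0
$$
is a difference of two subharmonic functions in $V$, which are finite and equal at a.e.\ $x\in Z$. Let $\lambda$ be the Riesz charge of $h$. At such a point Jensen's formula gives
$$
\int_0^r\lambda\big(\{|z-x|\le t\}\big)\frac{dt}t=\frac1{2\pi}\int_0^{2\pi}h(x+re^{i\theta})\,d\theta\ge0
$$
for all small $r$. So there are arbitrarily small discs centred at $x$ with non-negative charge. By Besicovitch's differentiation theorem, $d\lambda/d\omega\ge0$ a.e.\ on $Z$. In view of Lemma~\ref{lem:slope}(b), this implies
$$
\kappa^+(p_+)+\kappa^-(p_-)\le\frac{d\mu}{d\omega}+\kappa^+(G_+^\mu)+\kappa^-(G_-^\mu)\qquad\text{a.e.\ on }Z .
$$
As $A\to\infty$, $\kappa^\pm(p_\pm)$ increases to $\kappa^\pm(d)+\kappa^\pm(G_\pm^\mu)$, and the last term is finite a.e.
\end{proof}

\section{Poincar\'e and Kolchin, or asymptotic analysis based on self-similarity}\label{sec:symmetry}

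We first isolate the properties of the group that we need. A \emph{symmetry} of $\f$ is a univalent map $\gamma:V\to\C$ of a domain $V\subset\C$ meeting $J$, such that $\gamma(V\cap\Omega^\pm)\subset\Omega^\pm$ and \eqref{law} holds in $V\cap\Omega$ with $M$ meromorphic in $V$. Its \emph{stretching factor} on $V\cap J$ is
$$
j_\gamma:=\frac{d\gamma^*\omega}{d\omega}=\big|(\phi^{-1}\gamma\phi)'\big|\circ\phi^{-1}.
$$

\begin{assumption}\label{ass}
The vector $\f$ is independent at the boundary, and has a collection of symmetries with the following two properties.
\begin{enumerate}
\item[(S1)] For every $E\subset J$ with $\omega(E)>0$ and every $t>1$ there is a symmetry $\gamma$ such that
$\omega\{\xi\in E:\ \gamma(\xi)\in E,\ t<j_\gamma(\xi)<t^2\}>0$.
\item[(S2)] There are a bounded simply connected domain $B$ meeting $J$, with $B\cap\Omega$ connected, and a point $b\in B\cap\Omega$, such that for a.e.\ $\zeta\in\T$ there exist symmetries $\gamma_l$ defined on $B$ and numbers $\delta_l\to0$ with
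$$
\sup_B|\phi^{-1}\gamma_l-\zeta|\le\delta_l,\qquad \inf_l\,\delta_l^{-1}\big|(\phi^{-1}\gamma_l)'(b)\big|>0 .
$$
\end{enumerate}
\end{assumption}

This assumption is in force throughout the section, and stability of an index refers to the matrices of this collection.

Symmetries do not preserve polynomials, so we work with local approximants. A \emph{family} on a domain $V\subset\C$ meeting $J$ is a sequence of holomorphic rows $X_k=(X_{k,0},\dots,X_{k,s})$, together with numbers $n_k\to\infty$, such that $U=\ex X$ exists in $L^1_{\rm loc}(V)$. Let $\mu$ be the Riesz measure of $U$. We fix a stable index $i$ and put
$$
\rho=\frac{d\mu}{d\omega},\qquad w=U-\ex{X\f}\ge0\quad\text{in }V\cap\Omega,\qquad e=U-\ex{X_{\cdot,i}}\ge0\quad\text{in }V .
$$
If there is no stable index we put $e=0$. One should think of $\rho$ as the local degree of the approximant, and of $\kappa^+(w)$ as its local order of contact. The function $e$ is needed only for the zeros of $Q_{n,i}$.

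Let $\gamma$ be a symmetry with values in $V$, and let $c\not\equiv0$ be a holomorphic function such that $cM$ is holomorphic. The \emph{transplanted family} $X_k'=(X_k\circ\gamma)\,cM$ satisfies $X_k'\f=c\cdot(X_k\f)\circ\gamma$ and $X'_{k,i}=cM_{ii}\cdot X_{k,i}\circ\gamma$. Hence $U'=U\circ\gamma$, $w'=w\circ\gamma$, $e'=e\circ\gamma$, and
\begin{equation}\label{transplant}
\big(\rho',\,\kappa^+(w'),\,\kappa^\pm(e')\big)=j_\gamma\cdot\big(\rho,\,\kappa^+(w),\,\kappa^\pm(e)\big)\circ\gamma .
\end{equation}

\subsection{A dichotomy for the order of contact}

\begin{lemma}\label{lem:dichotomy}
For every family, a.e.\ on the set where $s\rho<\kappa^+(w)<\infty$ we have
$$
\kappa^+(w)+\kappa^+(e)+\kappa^-(e)\le(s+1)\rho .
$$
\end{lemma}

\begin{proof}
Consider $r$ families $X^1,\dots,X^r$ with the same $V$ and $n_k$, and give the data of $X^j$ the subscript $j$. Put
$$
W=X^1\wedge\dots\wedge X^r,\qquad d=U_1+\dots+U_r-\ex W\ge0 .
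$$
Call the $r$-tuple \emph{exceptional} if there are a set $E\subset V\cap J$ of positive measure and finite constants $\kappa_0,\beta^\pm,\rho_0\ge0$ with
\begin{equation}\label{constants}
\kappa_0>s\rho_0,\qquad\kappa_0+\beta^++\beta^->(s+1)\rho_0,
\end{equation}
such that on $E$
\begin{gather}
\kappa^+(w_j)\ge\kappa_0,\qquad\kappa^\pm(e_j)\ge\beta^\pm,\qquad\rho_j\le\rho_0\qquad(1\le j\le r),\label{bounds}\\
\kappa^+(w_1)<\infty,\qquad\kappa^+(d)<\infty .\notag
\end{gather}
Suppose that the lemma fails. Since the constants can be taken rational, there is an exceptional $1$-tuple. Take an exceptional tuple with the largest possible $r$; clearly $r\le s+1$. By Lemma~\ref{lem:key},
\begin{equation}\label{dbound}
\kappa^+(d)+\kappa^-(d)\le r\rho_0\qquad\text{a.e.\ on }E .
\end{equation}

\emph{Step 1: $r\le s$.} If $r=s+1$, then $W$ is a determinant. Its $i$-th column shows that $d\ge\min_je_j$. In $\Omega$ we may in addition replace a column $i'\ne i$ by the column with entries $X^j\f/f_{i'}$, so that there $d\ge\min_jw_j+\min_je_j$. Hence $\kappa^+(d)+\kappa^-(d)\ge\kappa_0+\beta^++\beta^-$, contrary to \eqref{constants} and \eqref{dbound}.

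\emph{Step 2: the order of contact of the span.} Let $S_k(z)$ be the span of the vectors $X_k^j(z)$, and let
$$
W\lrcorner\f=\sum_j(-1)^{j-1}(X^j\f)\,X^1\wedge\dots\wedge\widehat{X^j}\wedge\dots\wedge X^r
$$
be the contraction of $W$ with $\f$. Computing in an orthonormal basis of $S_k$, we see that $\|W_k\lrcorner\f\|/\|W_k\|$ is the norm of the functional $X\mapsto X\f$ on $S_k$. Therefore $u=\ex W-\ex{W\lrcorner\f}$ satisfies
$$
\max\big(0,\ \min_jw_j-d\big)\le u\le w_1 .
$$
By \eqref{dbound}, $0<\kappa_0-s\rho_0\le\kappa^+(u)<\infty$ a.e.\ on $E$. Choose $t>1$ so that \eqref{constants} remains true with $t^2\rho_0$ in place of $\rho_0$. After shrinking $E$, there is a $\kappa_1>0$ such that
\begin{equation}\label{pinch}
\kappa_1\le\kappa^+(u)<t\kappa_1\qquad\text{on }E .
\end{equation}

\emph{Step 3: transplantation.} By (S1) there are a disc $V'\subset V$, a symmetry $\gamma:V'\to V$ and a set $E'\subset E\cap V'$ of positive measure, with $\gamma(E')\subset E$ and $t<j_\gamma<t^2$ on $E'$. Let $Y^1,\dots,Y^r$ be the transplanted families, and $W'$ their exterior product. The functions that correspond to $d$ and $u$ are $d'=d\circ\gamma$ and $u'=u\circ\gamma$. Thus a.e.\ on $E'$,
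\begin{equation}\label{stretched}
\kappa^+(d')<\infty,\qquad\kappa^+(u')>t\kappa_1 .
\end{equation}
By \eqref{transplant}, each $Y^j$ satisfies \eqref{bounds} on $E'$, with $t^2\rho_0$ in place of $\rho_0$. But the tuple $(X^1,\dots,X^r,Y^j)$ is not exceptional. Hence
$$
d_j=U_1+\dots+U_r+\ex{Y^j}-\ex{W\wedge Y^j}
$$
has infinite slope a.e.\ on $E'$, and so does $d_*=\min_jd_j-d-d'$.

The distance from the unit vector $Y_k^j/\|Y_k^j\|$ to $S_k$ is $\|W_k\wedge Y_k^j\|/(\|W_k\|\,\|Y_k^j\|)$, and the limit $\ex{\,\cdot\,}$ of this quantity is $d-d_j$. Replace these unit vectors by their projections onto $S_k$, and take the exterior product. The product of the projections is a multiple of $W_k$, and the product of the unit vectors has $\ex{\,\cdot\,}=-d'$. So the sine $\theta_k$ of the angle between the complex lines through $W_k$ and $W_k'$ satisfies $\ex\theta\le-d_*$. Since
$$
\frac{\|W_k\lrcorner\f\|}{\|W_k\|}\le\frac{\|W_k'\lrcorner\f\|}{\|W_k'\|}+\theta_k\|\f\|,
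$$
we obtain $u\ge\min(u',d_*)$. Hence $\kappa^+(u)\ge\kappa^+(u')$ a.e.\ on $E'$, which contradicts \eqref{pinch} and \eqref{stretched}.
\end{proof}

\subsection{An inequality of Liouville type}

It remains to exclude an infinite order of contact. Fix a domain $B_0$ meeting $J$, with $\overline{B_0}\subset B$ and $B_0\cap\Omega$ connected, and a closed disc $L_0\subset B_0\cap\Omega$ free of poles of $\f$. For real $m\ge1$ put
\begin{equation}\label{defE}
\EE(m)=-\log\min\Big\{\max_{L_0}|X\f|:\ \sup_{B_0}\|X\|\le1,\ \max_{L_0}\|X\|\ge e^{-m}\Big\},
\end{equation}
where $X$ runs over the holomorphic rows in $B_0$. The minimum is attained by Montel's theorem, and it is not zero because $\f$ is independent at the boundary. So $\EE$ is finite and non-decreasing.

\begin{lemma}\label{lem:zoom}
Let $X$ be a family with $\kappa^+(w)=\infty$ on a set of positive measure. Let $m_k\to\infty$, $m_k\le n_k$, be such that $m_k^{-1}\log\|X_k\|$ converges in $L^1_{\rm loc}(V)$. Then for every $A>0$ there is a $\vartheta\in(0,1)$ such that $\EE(\vartheta m_k)\ge A\vartheta n_k$ for infinitely many $k$.
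\end{lemma}

\begin{proof}
We may assume that $m_k/n_k$ converges. Let $U_0=\lim m_k^{-1}\log\|X_k\|$, with Riesz measure $\mu_0$. By the Vitali covering lemma,
$$
\mu_0\big(\phi(\{|z-\zeta|\le\delta\})\big)=\mathcal O(\delta),\qquad\delta\to0,
$$
for a.e.\ $\zeta\in\T\cap\phi^{-1}(V)$. Fix such a $\zeta$ for which (S2) holds and $w$ has infinite slope at $\phi(\zeta)$.

In $B\cap\Omega$ write $\phi^{-1}\gamma_l=\zeta\exp(i\delta_l\psi_l)$. The maps $\psi_l$ are univalent, uniformly bounded, take values in $\HH$, and $|\psi_l'(b)|$ is bounded below. So a subsequence converges to a univalent map into $\HH$, and \eqref{slope} gives
\begin{equation}\label{blowup}
\delta_l^{-1}\,w\circ\gamma_l\to+\infty\qquad\text{locally in measure in }B\cap\Omega .
\end{equation}

The Riesz mass of $U_0\circ\gamma_l$ in $B$ is $\mathcal O(\delta_l)$. Hence $U_0\circ\gamma_l=\Re h_l+p_l$, where $h_l$ is holomorphic in $B$ and $p_l(z)=\int_B\log|z-t|\,d(\gamma_l^*\mu_0)(t)$. There is a $C>0$, independent of $l$, such that $p_l<C\delta_l$ in $B$ and the mean of $p_l$ over $L_0$ exceeds $-C\delta_l$. Let $Y_k^l$ be the transplant of $X_k$ by $\gamma_l$, multiplied by $\exp(-m_k(h_l+C\delta_l))$. Then $m_k^{-1}\log\|Y_k^l\|\to p_l-C\delta_l<0$ in $L^1_{\rm loc}(B)$. So for fixed $l$ and large $k$, the row $Y_k^l$ is admissible in \eqref{defE} with $m=2C\delta_lm_k$.

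On the scale $n_k$ we have $\ex{Y^l\f}=\ex{Y^l}-w\circ\gamma_l\le-w\circ\gamma_l$. The functions $\delta_l^{-1}\ex{Y^l\f}$ are thus non-positive and subharmonic, and tend to $-\infty$ in measure by \eqref{blowup}. By the mean value inequality they do so uniformly on $L_0$. Choose $l$ so that $\vartheta=2C\delta_l<1$ and $\max_{L_0}\ex{Y^l\f}<-A\vartheta$, and apply Hartogs' lemma.
\end{proof}

\begin{lemma}\label{lem:liouville}
The ratio $\EE(m)/m$ is bounded above. Consequently, every family satisfies $\kappa^+(w)\le(s+1)\rho$ a.e.
\end{lemma}

\begin{proof}
Suppose that the ratio is unbounded. Then there are $m_k\to\infty$ with $\EE(m_k)/m_k\to\infty$ and
\begin{equation}\label{record}
\EE(m)/m\le2\,\EE(m_k)/m_k,\qquad1\le m\le m_k .
\end{equation}
Let $X_k$ be extremal in \eqref{defE} for $m=m_k$, and put $n_k=\EE(m_k)$. Along a subsequence, $m_k^{-1}\log\|X_k\|$ converges in $L^1_{\rm loc}(B_0)$. On the scale $n_k$ we therefore have a family with $U=0$ and $\rho=0$. Its function $w$ is non-negative and superharmonic (or identically $+\infty$) in the domain $B_0\cap\Omega$, and $w\ge1$ inside $L_0$. By Lemma~\ref{lem:slope}(a), $\kappa^+(w)>0$. By Lemma~\ref{lem:dichotomy}, $\kappa^+(w)=\infty$ a.e. Now Lemma~\ref{lem:zoom} with $A=3$ contradicts \eqref{record}.

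For an arbitrary family, Lemma~\ref{lem:zoom} with $m_k=n_k$ and $A>\sup\EE(m)/m$ shows that $\kappa^+(w)<\infty$ a.e. The inequality then follows from Lemma~\ref{lem:dichotomy}.
\end{proof}

\subsection{Asymptotic analysis}

We return to polynomials. Let $X_k\in\PP_{n_k}^{s+1}$ with $\max_K\|X_k\|=1$. By the Bernstein--Walsh inequality and Hartogs' lemma, a subsequence is a family on $\C$ with $U\le g$ and $\max_KU=0$. Near infinity we use $z^{-n_k}X_k$ in place of $X_k$. Then $\mu$ becomes a probability measure on $\overline\C$, and $w$ is defined in all of $\Omega$. By Lemma~\ref{lem:liouville}, $w\not\equiv\infty$. So the zero counting measures of $X_k\f$, divided by $n_k$, converge in $\Omega$ to a measure $\nu$, and the Riesz charge of $w$ is $\mu-\nu$.

The function $w+G^\mu$ is non-negative and superharmonic in $\Omega$. By Lemma~\ref{lem:liouville} its flux is at most $(s+1)\rho\,\omega+\widehat\mu$, which is finite. Lemma~\ref{lem:slope}(b),(c) give
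\begin{equation}\label{master}
w=G^\nu-G^\mu,\qquad\widehat\nu\le(s+1)\rho\,\omega+\widehat\mu,
\end{equation}
and in particular
\begin{equation}\label{mass}
\nu(\Omega)\le(s+1)\,\mu(J)+\mu(\Omega)\le s+1 .
\end{equation}

\begin{theorem}\label{thm:abstract}
Under Assumption~\ref{ass}, assertions (i)--(iii) of Theorem~\ref{thm:main} hold.
\end{theorem}

\begin{proof}
(i) By independence, $X\f\not\equiv0$ for $X\ne0$. Suppose that $X_k\f$ has $N_k>(s+1+\varepsilon)\deg X_k+k$ zeros in $L$. Taking $n_k=\lfloor N_k/(s+1+\varepsilon)\rfloor$ we get $\nu(L)\ge s+1+\varepsilon$, contrary to \eqref{mass}.

(ii) Let $X_k=\bm Q_{n_k}$ be any subsequence. By \eqref{HP}, $\nu\ge(s+1)\delta_\infty$. So \eqref{mass} forces $\nu=(s+1)\delta_\infty$ and $\mu(J)=1$. Then \eqref{master} gives $\rho\ge1$, whence $\mu=\omega$ and $w=(s+1)g$. The function $U-g$ is harmonic and non-positive in $\C$, and $\max_KU=0$. Hence $U=g$ and $\ex R=-sg$. These limits are harmonic in $\Omega\cap\C$ and do not depend on the subsequence, which proves (ii).

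(iii) Now $\rho=1$ and $\kappa^+(w)=s+1$, so Lemma~\ref{lem:dichotomy} gives $\kappa^\pm(e)=0$. In $\Omega$ the function $e$ is non-negative and superharmonic, so it vanishes by Lemma~\ref{lem:slope}(a). Thus $\ex{Q_{\cdot,i}}=g$ in $\Omega$, and by upper semicontinuity also on $J$.

Let $\mu_i$ be the Riesz measure of $\ex{Q_{\cdot,i}}$, and $\sigma$ its restriction to $\Omega^-$. By the Poisson--Jensen formula, $e$ is the Green potential of $\sigma$ in $\Omega^-$, extended by zero. Comparing Riesz charges, we get $\omega-\mu_i=\widehat\sigma-\sigma$. So the flux $\widehat\sigma$ of $e$ from $\Omega^-$ is at most $\omega$. It is therefore absolutely continuous, and equals $\kappa^-(e)\,\omega=0$. Hence $\sigma=0$ and $\mu_i=\omega$.
\end{proof}

\section{Case of a lattice: modular and automorphic functions}\label{sec:lattice}

We use two classical theorems of Hopf and Hedlund: for a lattice $\Gamma$, the geodesic flow and the horocycle flow on $\Gamma\backslash PSL_2(\R)$ are ergodic with respect to Haar measure. See e.g.\ \cite{BM}.

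\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases of Definition~\ref{def:types}, the elements of $\Gamma$, restricted to small domains away from their poles, induce symmetries of $\f$. By Theorem~\ref{thm:abstract} it suffices to check (S1) and (S2). We do so in the modular case, where $\phi(q)=1/q$. The automorphic case differs only in that $\tau\mapsto e^{2\pi i\tau}$ is replaced by a M\"obius map of $\HH$ onto $\D$.

Ergodicity of the horocycle flow means that $\Gamma$ acts ergodically on the quotient of $PSL_2(\R)$ by a unipotent subgroup. This is the action $(x,y)\mapsto(\gamma x,\gamma'(x)y)$ on $\R\times(0,\infty)$. Lift $E$ to $\R$ and put $\eta=t^{1/2}$. By ergodicity, some $\gamma$ maps a part of positive measure of $E\times(1,\eta)$ into $E\times(\eta^3,\eta^4)$. On that part $t<\gamma'(x)<t^2$, which is (S1).

Ergodicity of the geodesic flow implies that for a.e.\ $h\in PSL_2(\R)$ the cosets of the maps $\tau\mapsto h(\delta\tau)$ accumulate, as $\delta\to0$, at the coset of the identity. Putting $x=h(0)$, we find for a.e.\ $x\in\R$ elements $\gamma_l\in\Gamma$ and numbers $\varepsilon_l\to0$ such that
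$$
(\gamma_l(\tau)-x)/\varepsilon_l\to\tau\qquad\text{locally uniformly in }\C .
$$
This gives (S2), with $B$ the image of the disc $|\tau|<1/4$ and $\delta_l$ a constant multiple of $\varepsilon_l$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pade}]
Assertions (i) and (ii) are the case $s=1$ of Theorem~\ref{thm:main}, since $f-\pi_n=R_n/Q_n$.

For (iii), put $c=1/\cp(L,K)$, and let $\lambda$ be the Green equilibrium measure of $L$ in $\Omega$, so that $G^\lambda\le c$. Suppose that $\Delta_n<e^{-an}$ for infinitely many $n$. For the corresponding approximants, \eqref{master} gives $G^\nu\ge w\ge a$ in the interior of $L$. Then $G^\nu\ge a$ on $L$, because a domain is not thin at its boundary points. By \eqref{mass},
$$
a\le\int G^\nu d\lambda=\int G^\lambda d\nu\le2c .
$$
So $-\log\Delta_n\le(2c+o(1))n$. On the other hand, Prokhorov's theorem \cite{Pr} states that
$$
\limsup_n\,(\Delta_1\cdots\Delta_n)^{1/n^2}\le\exp(-1/\cp(L,F))
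$$
whenever $f$ is holomorphic outside a compact set $F$ disjoint from $L$. We take for $F$ the union of $K$ and the poles of $f$, so that $\cp(L,F)=\cp(L,K)$. Since $-\log\Delta_n$ is non-decreasing, the two estimates together force $-n^{-1}\log\Delta_n\to2c$.
\end{proof}

We turn to examples. Since the orbits of $\Gamma$ are dense in the boundary, a function of modular type that continues meromorphically across one point of the circle continues across all of them.

\subsection*{Modular forms} Let $F=q^\alpha f$ be non-constant, with $F(\gamma\tau)=\chi(\gamma)(c\tau+d)^kF(\tau)$ for all $\gamma\tau=(a\tau+b)/(c\tau+d)$ in a lattice. The complex numbers $\alpha$, $k$ and $\chi(\gamma)\ne0$ are arbitrary. Clearly $f$ is of modular type. If it continued across the circle, then letting $\tau\to-d/c$ in
$$
(F'/F)(\gamma\tau)=kc\,(c\tau+d)+(c\tau+d)^2\,(F'/F)(\tau),\qquad c\neq0,
$$
would show that the periodic function $F'/F$ tends to zero as $\tau\to\infty$, so that $F$ would be constant. Hence Corollary~\ref{cor:pade} applies. This covers the first three series in \eqref{classical}.

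\subsection*{Mock theta functions} By the work of Zwegers, see \cite{Za}, each of Ramanujan's mock theta functions, multiplied by a power of $q$, transforms under a congruence subgroup like a form of weight $1/2$, up to an added constant multiple of
$$
\int_{d/c}^{i\infty}h(u)\,(u+\tau)^{-1/2}\,du .
$$
Here $h$ is a cusp form of weight $3/2$. Tilting the ray of integration towards the real axis continues this term to $\C_I$. These series have integer coefficients and are not rational, so the circle is their natural boundary by the P\'olya--Carlson theorem.

\subsection*{The divisor function} Let $f=\sum q^n/(1-q^n)$. The function $f(\tau)-\tau^{-1}f(-1/\tau)$ continues analytically to $\C\setminus(-\infty,0]$; see \cite[Theorem~1]{BC}. This is the law \eqref{law} for $S\tau=-1/\tau$ and $I=(0,\infty)$.

The law for all $\gamma\in PSL_2(\Z)$ follows by induction on $|c|$. The law for $\gamma$ to the left of its pole is the inverse of the law for $\gamma^{-1}$ to the right of its pole. So it suffices to treat $c>0$ and $I=(-d/c,\infty)$. By periodicity we may assume that $-c<a\le0$. Then $\gamma(I)\subset(-\infty,0)$, so $S\gamma$ maps $I$ into $(0,\infty)$, and its lower left entry is smaller than $c$ in modulus. It remains to write $\gamma=S\circ(S\gamma)$. The circle is again the natural boundary by the P\'olya--Carlson theorem.

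\subsection*{Automorphic functions} Let $f$ be non-constant and invariant under a group $\Gamma$ as in Definition~\ref{def:types}(b), and let $\f=(1,f,\dots,f^s)^T$. All indices are stable. Suppose that $\sum a_jf^j=0$ near $\xi\in J$. Evaluating along an orbit that tends to a point $x\in J$ near $\xi$, we get $\sum a_j(x)f(z)^j=0$ for all $z$. So the $a_j$ vanish on an arc, and hence identically. Theorem~\ref{thm:main} therefore applies for every $s$.

\subsection*{Ramanujan's system} Let $E_2$, $E_4$, $E_6$ be the Eisenstein series.

\begin{proposition}\label{prop:nesterenko}
For every $D\ge1$ and $\varepsilon>0$ there is a $C$ such that
$$
\operatorname{ord}_{q=0}A(q,E_2,E_4,E_6)\le\big((D+1)^3+\varepsilon\big)\,n+C
$$
for every non-zero polynomial $A$ of degree at most $n$ in $q$ and at most $D$ in each of the other variables.
\end{proposition}

The constant $(D+1)^3$ is optimal, by a count of coefficients. Nesterenko's bound \cite{Ne} is a large absolute constant times $D^3n$; unlike ours, it is uniform in $D$.

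\begin{proof}
Let $\f$ consist of the $(D+1)^3$ monomials. It is of modular type, because $E_4$ and $E_6$ are modular forms and $E_2(\gamma\tau)=(c\tau+d)^2E_2(\tau)+\frac{6c}{\pi i}(c\tau+d)$. By Theorem~\ref{thm:main}(i), we only have to check independence.

Suppose that $P(\tau;E_2,E_4,E_6)=0$, where $P\ne0$ is a polynomial whose coefficients are holomorphic near a real point $x_0$. Let $P^*$ be its part of highest weight, $E_k$ having weight $k$. Let $x$ be real and near $x_0$, and let $y\in\R$. Since the pairs of fixed points of hyperbolic elements are dense, there is a sequence in $SL_2(\Z)$ with $c\to\infty$, $a/c\to x$ and $d/c\to y$. Evaluate the relation at $\gamma\tau$ and divide by the highest power of $c\tau+d$. In the limit,
$$
P^*\Big(x;\ E_2(\tau)+\frac6{\pi i(\tau+y)},\ E_4(\tau),\ E_6(\tau)\Big)=0 .
$$
As $y$ is arbitrary and $E_4$, $E_6$ are algebraically independent, $P^*(x;\cdot)=0$ for all such $x$. This is a contradiction.
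\end{proof}

\section{Hankel and P\'olya, or asymptotic analysis based on integrality}\label{sec:integer}

Now $K$ is again any regular compact set with connected complement, $\cp K=1$, and $f$ is meromorphic in $\Omega$. Put $C_\delta=\{g=\delta\}$, and fix $T$ so large that $C_T$ is an analytic Jordan curve surrounding all the poles of $f$. P\'olya's inequality says that $\limsup|H_m|^{1/m^2}\le1$. We show that a single approximant which does better than expected makes it strict.

\begin{lemma}\label{lem:hankel}
Let $A_k\in\PP_{n_k}$ with $\max_K|A_k|=1$, and let $F_k$ differ from $A_kf$ by a polynomial. Suppose that $U=\ex A$ and $v=\ex F$ exist, in the sense of Section~\ref{sec:flux}, and that for some $\lambda>0$
$$
\max_{C_T}U<\lambda T,\qquad\max_{C_T}v<-\lambda T .
$$
If $m_k/n_k\to\lambda$, then $\limsup|H_{m_k}|^{1/m_k^2}<1$.
\end{lemma}

\begin{proof}
We omit the index $k$ and take it large. By Hartogs' lemma $\max_KU=0$, and there is a $c>0$ such that
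\begin{equation}\label{margins}
|A|\le e^{(\lambda T-5c)n},\qquad|F|\le e^{-(\lambda T+5c)n}\qquad\text{on }C_T .
\end{equation}
Moreover, there is an $\varepsilon>0$ such that
\begin{equation}\label{multiples}
\max_K|aA|\ge e^{-cn}\qquad\text{whenever }\deg a\le\varepsilon n,\quad\max_{C_T}|a|=1 .
\end{equation}
Indeed, otherwise this would fail for a sequence of polynomials $a$ of degree $o(n)$. For these $\ex a=0$, and the Bernstein--Walsh inequality would give $U=\ex{aA}\le g-c$, contrary to $\max_KU=0$.

Take $0<\delta<\min(T,c/\lambda)$ such that $C_\delta$ is smooth and avoids the poles of $f$. Let $\Pi$ be the polynomial whose zeros are the poles of $f$ outside $C_\delta$, with their multiplicities. Equip $\PP_{m-1}$ with the norm of $L^2(C_\delta,|dz|)$, and consider on it the bilinear forms
$$
\mathcal B(p,b)=\frac1{2\pi i}\oint_{C_T}pbf\,dz,\qquad\mathcal B_\delta(p,b)=\frac1{2\pi i}\oint_{C_\delta}pbf\,dz .
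$$
Implied constants may now depend on $\delta$. If $\|b\|=1$, then $b=\mathcal O(1)$ on $K$ by Cauchy's formula, and so $b=\mathcal O(e^{mT})$ on $C_T$. Thus $\|\mathcal B\|\le e^{\mathcal O(n)}$, while $\|\mathcal B_\delta\|=\mathcal O(1)$. The rank of $\mathcal B-\mathcal B_\delta$ is at most $\deg\Pi$.

Let $\Phi_j$ be the monic Fekete polynomials of $K$, so that $j^{-1}\log|\Phi_j|\to g$ locally uniformly in $\Omega\cap\C$. For $a$ as in \eqref{multiples}, let $p\in\PP_{m-1}$ interpolate $aA$ at the zeros of $\Phi_m$. By Hermite's formula on $C_T$ and \eqref{margins},
$$
|aA-p|\le e^{(\lambda\delta-5c+o(1))n}\le e^{-4cn}\qquad\text{on }C_\delta\text{ and on }K .
$$
Together with \eqref{multiples} this gives $e^{-cn}=\mathcal O(\|p\|)$. In particular, the linear map $a\mapsto p$ is injective. If $\Pi$ divides $a$ and $\|b\|=1$, then by \eqref{margins}
$$
\oint_{C_\delta}aAbf\,dz=\oint_{C_T}abF\,dz=\mathcal O(e^{-4cn}),
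$$
and hence $|\mathcal B_\delta(p,b)|\le e^{-2cn}\|p\|$.

So $\mathcal B_\delta$ has at least $\varepsilon n-\deg\Pi$ singular values not exceeding $e^{-2cn}$. Since $\mathcal B$ is a perturbation of $\mathcal B_\delta$ of bounded rank, the product of the singular values of $\mathcal B$ is at most $\exp(-2c\varepsilon n^2+\mathcal O(n))$.

The matrix of $\mathcal B$ in the basis of monomials is the Hankel matrix. Therefore $|H_m|$ equals this product times the Gram determinant of the monomials. By Hadamard's inequality the latter is at most $\prod_{j<m}\|\Phi_j\|^2=\exp(\delta m^2+o(m^2))$. Thus
$$
\log|H_m|\le\big(\delta\lambda^2-2c\varepsilon+o(1)\big)\,n^2 .
$$
As $c$ and $\varepsilon$ do not depend on $\delta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integer}]
The $H_m$ are integers. So under the hypotheses of Lemma~\ref{lem:hankel}, \emph{the index $m_k$ is not normal for large $k$}.

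Recall the block structure of the Pad\'e table \cite{BG}. If $n$ is normal, then $\deg Q_n=n$, $R_n=\mathcal O(z^{-n^+})$, and $\pi_N=\pi_n$ for $n\le N<n^+$. We normalize $\max_K|Q_n|=1$.

\emph{Step 1: a priori bounds.} Let $n\le N$ be normal indices, with $n/N\to t$ and $\liminf n^+/N\ge\lambda>0$ as $N\to\infty$ along a sequence. On the scale $N$, the limits $U=\ex{Q_n}$ and $v=\ex{R_n}$ satisfy
\begin{equation}\label{apriori}
U\le tg,\qquad\max_KU=0,\qquad v\le-\lambda g .
\end{equation}
The first two relations are the Bernstein--Walsh inequality and Hartogs' lemma. For the third, note that outside $C_\delta$ the function $\Pi R_n$ is the Cauchy integral of $\Pi Q_nf$ over $C_\delta$. So it is $\mathcal O(e^{\delta N})$ on $C_{2\delta}$. The maximum principle gives $v\le\delta-\lambda(g-2\delta)$ outside $C_{2\delta}$, and we let $\delta\to0$.

For $N=n$, the functions $U-g$ and $v+g$ are non-positive and subharmonic in $\Omega\cap\C$. Each of them is either identically zero or strictly negative. By Lemma~\ref{lem:hankel} with $m=n$ they are not both negative:
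\begin{equation}\label{alternative}
U=g\qquad\text{or}\qquad v=-g .
\end{equation}
It follows that in \eqref{apriori}
\begin{equation}\label{beforeblock}
U=tg\ \text{ in }\Omega\qquad\text{whenever }t<\lambda .
\end{equation}
For $t>0$ this is \eqref{alternative}, rescaled. For $t=0$ it holds because a subharmonic function bounded above in $\C$ is constant.

\emph{Step 2: proof of (i).} It suffices to show that every sequence of indices $N$ has a subsequence along which $v-U\le-g$ a.e., where $n$ is the normal index with $n\le N<n^+$. If $n/N\to t<1$, this follows from \eqref{apriori} and \eqref{beforeblock} with $\lambda=1$. So we may assume that $N=n$. If $U=g$, then $v-U\le-2g$. There remains the case
$$
U<g,\qquad v=-g .
$$

Choose $\lambda_0\in(0,1)$ with $\max_{C_T}U<\lambda_0T$. By Lemma~\ref{lem:hankel}, the ratios $m/n$ with $m$ normal have no limit point in $[\lambda_0,1)$. Let $l$ be the largest normal index not exceeding $\lambda_0n$. Then $l^+\le n$ and $l^+/n\to1$, and we may assume that $l/n\to t<1$. On the scale $n$, Step~1 gives $\ex{Q_l}=tg$ and $\ex{R_l}\le-g$. In fact $\ex{R_l}=-g$: otherwise Lemma~\ref{lem:hankel}, applied to $Q_l$ with $m=n$, would show that $n$ is not normal.

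Now
$$
S=Q_nR_l-Q_lR_n=Q_lP_n-Q_nP_l
$$
is a polynomial of degree at most $n-l^+=o(n)$. Hence $\ex S$ is a constant, possibly $-\infty$. The two terms $Q_nR_l$ and $Q_lR_n$ have the limits $U-g$ and $tg-g$. So a.e.\ on the set where $U<tg$ we have $(t-1)g=\ex S$. The level sets of $g$ in $\Omega$ have zero area, so $U\ge tg\ge0$ a.e. Thus $v-U\le-g$.

\emph{Step 3: proof of (ii) and (iii).} Suppose that $m^+/m\to1$. Then we may take $N=n$, and every $\lambda>0$ is a limit of ratios $m/n$ with $m$ normal. Lemma~\ref{lem:hankel} with $\lambda$ slightly less than $1$ excludes $U<g$, and with $\lambda$ slightly greater than $1$ it excludes $v<-g$. So $U=g$ and $v=-g$. Both are harmonic, and therefore $|f-\pi_n|^{1/n}\capto e^{-2g}$.

Otherwise $n^+/n\ge\lambda>1$ for infinitely many normal $n$. Along these indices $U=g$ by \eqref{beforeblock}, so that $n^{-1}\log|Q_n|\capto g$, while $v\le-\lambda g$. Hence $\pi_n$ converges in capacity along this subsequence, at a rate strictly faster than $e^{-2ng}$.
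\end{proof}

\section{Wrapping up, or what each of the two methods gives}

For the series \eqref{classical} both methods apply. Integrality gives convergence, and by Theorem~\ref{thm:integer}(iii) it reduces the exact rate to the absence of long blocks in the Pad\'e table. Self-similarity excludes such blocks. Indeed, for normal $m$ the difference $f-\pi_m$ vanishes at infinity to order $m+m^+$, so Corollary~\ref{cor:pade}(ii) gives $m^+/m\to1$. For example, a linear recurrence of order $n$ with constant coefficients can reproduce at most $(2+o(1))n$ initial values of the partition function or of the divisor function.

Two lacunary series show the limits of each method. For $f=\sum q^{k!}$ and $N=(k+1)!-k!-1$, the approximant $\pi_N$ is the partial sum of degree $k!$, and $|f-\pi_N|^{1/N}\to|q|$. So the rate in Theorem~\ref{thm:integer}(i) cannot be improved.

The series $f=\sum q^{3^k}$ has a natural boundary and satisfies $f(q^3)=f(q)-q$. The inverse branches of the iterates of $q\mapsto q^3$ are symmetries with property (S2). But all the stretching factors obtained in this way are powers of $3$, so (S1) fails. So does the conclusion, since the partial sum of degree $3^k$ has order of contact $3^{k+1}$. Self-similarity alone is thus not enough for Roth's exponent; what we used is self-similarity with factors arbitrarily close to $1$.

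Both methods are confined to $n$-th root asymptotics. The constant $C$ in Theorem~\ref{thm:main}(i) comes from compactness and is not effective. Corollary~\ref{cor:pade} shows that a compact subset of $\Omega$ contains $o(n)$ spurious poles, but it gives no finer description of them, of the kind available for algebraic functions in \cite{AY,MRS}. Finally, we do not settle Kolchin's question for general non-linear equations, whose solutions need not have any symmetries.

\end{document}
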